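\documentclass[11pt, twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amstext,hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{fact}[theor]{Fact}

\newcommand{\tp}{\mathrm{tp}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\title[Homogeneous NTP$_2$ structures]
{Homogeneous NTP$_2$ structures have finite burden and are simple or have the strict order property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\mcM$ be homogeneous in a finite relational vocabulary, of any arity, and let $\mcM$ be NTP$_2$.
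We prove that $\mcM$ has finite burden, and that $\mcM$ is simple unless it has the strict order property.
Both statements hold for every NTP$_2$ structure which is interpretable in a homogeneous one.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

\noindent
In this article a structure is {\em homogeneous} if it is countably infinite, its vocabulary consists of finitely many
relation symbols, and each isomorphism between two of its finite substructures is the restriction of an automorphism.
Such a structure has elimination of quantifiers and is $\omega$-categorical \cite{Hod}; for a survey see \cite{Mac}.
Properties of a complete theory are also attributed to its models.

A recurring theme is that homogeneity turns a qualitative tameness assumption into the finiteness of a rank.
For stable structures this underlies the theory of Lachlan and his collaborators \cite{CL, Lach}.
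Koponen \cite{Kop16} proved that a simple homogeneous structure with a binary vocabulary is supersimple with finite
SU-rank, and expected the restriction on the arity to be superfluous.
After partial results, among them \cite{Kop19} on ternary vocabularies, Baldwin, Freitag and Mutchnik \cite{BFM} proved that
every simple homogeneous structure is supersimple with finite SU-rank and 1-based.
In another direction, a homogeneous structure without the independence property (NIP) has finite dp-rank, because the number of
1-types over a finite set is polynomial in the size of the set. Such structures are studied in \cite{OS, Sim22}.

The standard common generalization of simplicity and NIP is NTP$_2$, the absence of the tree property of the second kind
\cite{Che, CK}. The generic ordered graph is a homogeneous example which is neither simple nor NIP.
The dimension belonging to this class is the {\em burden} \cite{Adl}. It is the dp-rank in NIP theories, and in simple theories it is
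the supremum of the weights of types, which is at most the SU-rank. So one wants to know whether the finiteness results above
are instances of one theorem about NTP$_2$ structures. One also wants to know how much is gained by passing from
simplicity to NTP$_2$. By a theorem of Shelah \cite[Theorem II.4.7]{She}, an unstable NIP theory has the strict order property,
and Chernikov \cite{Che} asked whether the same is true of a nonsimple NTP$_2$ theory. (See \cite{DM, Mut} for related
questions.) We answer both questions for homogeneous structures.

\begin{theor}\label{finite burden}
Suppose that $\mcN$ is NTP$_2$ and interpretable in a homogeneous structure.
Then every finite tuple of variables has finite burden in $\mcN$.
\end{theor}

\begin{theor}\label{dichotomy}
Suppose that $\mcN$ is NTP$_2$ and interpretable in a homogeneous structure.
Then $\mcN$ is simple or has the strict order property.
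\end{theor}

\noindent
The homogeneous structure in which $\mcN$ is interpreted is arbitrary; it need not be NTP$_2$.
Theorem~\ref{dichotomy} and the result of \cite{BFM} quoted above give a statement about all homogeneous structures.

\begin{cor}\label{trichotomy}
Every homogeneous structure has the tree property of the second kind, or has the strict order property, or is
supersimple with finite SU-rank and 1-based.
\end{cor}

\noindent
Each alternative can hold without the other two, as is shown by the generic triangle-free graph, by $(\mbQ,<)$ and by the random graph.

Neither of the known routes to a finite rank is open for NTP$_2$ structures. Types over finite sets can be exponentially many,
and there are no canonical bases and no symmetric forking.
The difficulty in Theorem~\ref{finite burden} is that NTP$_2$ bounds the depth of an inp-pattern only for one formula at a time,
while deeper patterns might use longer and longer formulas.
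We show that, in any NTP$_2$ theory, each row of a pattern can be replaced by a row which is read off from an indiscernible array of
realizations of the paths. A homogeneous structure has only finitely many types of such arrays.
Finiteness of this kind, for sequences, is also the way in which homogeneity enters in \cite{BFM}.
That dp-rank can be witnessed by realizations was shown by Kaplan and Simon \cite{KS14}.

The part which the independence theorem plays in \cite{Kop16} is played here by amalgamation results for indiscernible sequences,
valid in all NTP$_2$ theories. They are related in spirit to the base change lemmas for NIP theories in \cite{Sim13}
and to the study of alternation in \cite{KS}. One of our tools, Lemma~\ref{resilience}, says that NTP$_2$ theories are
{\em resilient}. Ben Yaacov and Chernikov \cite{BC} introduced this property, proved it for simple and for NIP theories, and
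conjectured it in general. Since we know of no published proof, we include one.

Two things are not proved here. The bound in \cite{Kop16} is the number of 2-types, whereas our bound on the burden depends on the
theory in a way that we do not make explicit. Also, we do not know whether dividing in a homogeneous NTP$_2$ structure is always
witnessed by an NIP formula, which would be a counterpart of 1-basedness.

Section~\ref{Preliminaries} fixes terminology and isolates the one consequence of homogeneity that we use.
Section~\ref{Auxiliary} contains the amalgamation results.
Theorem~\ref{finite burden} is proved in Section~\ref{Finiteness of burden} and Theorem~\ref{dichotomy} in
Section~\ref{Strict order}.

\section{Preliminaries}\label{Preliminaries}

\noindent
We work in a sufficiently saturated and strongly homogeneous model of a countable complete theory $T$.
Letters such as $a, b, c, x, y, w$ denote finite tuples, and $\equiv_A$ denotes equality of types over $A$.
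A family of formulas is {\em $m$-inconsistent} if no $m$ of its members have a common solution.

An {\em inp-pattern of depth $n$} in the variables $x$ consists of formulas $\varphi_i(x,y_i)$, numbers $m_i$ and tuples
$b_{i,j}$, for $i<n$ and $j<\omega$, such that each {\em row} $\{\varphi_i(x,b_{i,j}) : j<\omega\}$ is $m_i$-inconsistent and each
{\em path} $\{\varphi_i(x,b_{i,\eta(i)}) : i<n\}$, where $\eta : n \to \omega$, is consistent.
The {\em burden} of $x$ is the supremum of the depths of such patterns.
$T$ is {\em NTP$_2$} if there is no pattern of infinite depth in which all $\varphi_i$ are equal and all $m_i$ are equal.
By compactness we then have the following.

\begin{fact}\label{NTP2 bound}
Let $T$ be NTP$_2$. For all $\varphi(x,y)$ and $m$ there is $N(\varphi,m)<\omega$ such that no family
$(\varphi(x,b_{i,j}) : i,j<N(\varphi,m))$ has $m$-inconsistent rows and consistent paths.
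\end{fact}

\noindent
$T$ is {\em simple} if there are no $\varphi(x,y)$, $m$ and $(b_\nu : \nu\in\omega^{<\omega})$ such that the instances of $\varphi$
along each branch are consistent and the instances at the immediate successors of each node are $m$-inconsistent.
$T$ has the {\em strict order property} if the instances of some formula define an infinite chain under inclusion.

If $c=(c_t)$ is a sequence, then $c_Y$ is its restriction to the set $Y$ of indices, and $c_{\bar t}=(c_{t_1},\ldots,c_{t_n})$.
The letter $\delta$ stands for the type over $\emptyset$ of an infinite indiscernible sequence, that is, for the list of the types of its increasing
$n$-tuples. A {\em $\delta$-sequence} is a sequence, finite or infinite, all of whose increasing tuples have these types.
An order isomorphism between the index sets of two $\delta$-sequences is induced by an automorphism. We use this constantly.

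A {\em coloured order} is a countable dense linear order without endpoints, partitioned into finitely many dense sets, its
{\em colours}. Two coloured orders with the same list of colours are isomorphic.
Any countable linear order whose points are labelled by these colours embeds into them.
A sequence indexed by a coloured order is {\em colour-indiscernible over $A$} if the type over $A$ of an increasing
tuple depends only on the colours of its indices.

A family $(a_\eta : \eta\in\mbQ^n)$ is an {\em indiscernible array} if the type of $(a_{\eta_1},\ldots,a_{\eta_p})$ depends only on
its {\em order pattern}, by which we mean the order types of the $n$ tuples $(\eta_1(i),\ldots,\eta_p(i))$, $i<n$.

\begin{fact}\label{extraction}
(i) For every sequence $c$ on a coloured order and every set $A$ there is a sequence $c'$ on the same order which is
colour-indiscernible over $A$, such that a formula over $A$ which holds of all increasing tuples of $c$ with given colours also holds of
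the tuples of $c'$ with these colours.\\
(ii) For every family indexed by $\omega^n$ or $\mbQ^n$ there is an indiscernible array such that a formula which holds of all tuples of the family with a given
order pattern also holds of the tuples of the array with this pattern.
\end{fact}

\noindent
For (i), choose successive blocks of indices, each containing one index of every colour. Extract from the blocks an $A$-indiscernible sequence
indexed by the given order, and let $c'_t$ be the entry of the $t$-th block which has the colour of $t$.
Part (ii) follows from the product Ramsey theorem \cite{GRS} and compactness.

\begin{defin}{\rm
$T$ has {\em few arrays} if, for each length of tuples, there are only finitely many types of indiscernible arrays
$(a_{j,t} : j,t\in\mbQ)$ of tuples of that length.
}\end{defin}

\noindent
Constant arrays show that such a theory is $\omega$-categorical. Arrays of the form $a_{j,t}=(a_t,\rho)$ show that there are only finitely many
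types over a finite tuple $\rho$ of $\rho$-indiscernible sequences of tuples of a given length.

\begin{lem}\label{few arrays}
If $\mcN$ is interpretable in a homogeneous structure $\mcM$, then the theory of $\mcN$ has few arrays.
\end{lem}

\pf
Let $k\geq 2$ bound the arities in the vocabulary of $\mcM$. By elimination of quantifiers, the type of an indiscernible array in a model of $Th(\mcM)$ is
determined by the atomic type of a $k\times k$ subarray. So $Th(\mcM)$ has few arrays.

Now take an indiscernible array in a model of $Th(\mcN)$. We may assume that this model is interpreted in an elementary extension of $\mcM$.
Choose representatives of the entries, append to each of them the finitely many parameters of the interpretation, and apply
Fact~\ref{extraction}(ii). We get an indiscernible array for $Th(\mcM)$, of tuples whose length depends only on the length of the original entries,
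and its type determines the type of the original array.
\epf

\section{Auxiliary results about indiscernible sequences}\label{Auxiliary}

\noindent
In this section $T$ is an arbitrary NTP$_2$ theory and $Q$ is a countable dense linear order without endpoints.
A {\em box} is a product $B=I_1\times\ldots\times I_n$ of nonempty open intervals $I_1<\ldots<I_n$ of $Q$, called its {\em sides}.
For $Y\subseteq Q$ let $B(Y)=B\cap Y^n$.
A formula $\theta(\bar y)$ is {\em dense in $B$ along $c_Y$} if, for every box $B'\subseteq B$, there is $\bar t\in B'(Y)$ such that $\theta(c_{\bar t})$ holds.
We use NTP$_2$ mainly in the following form.

\begin{lem}\label{dense formulas}
Let $X\subseteq Q$ be dense, let $c_X$ be indiscernible and let $N=N(\theta,m)$.
If $\theta(\bar y,d_j)$ is dense in $B$ along $c_X$ for every $j<N$, then $\{\theta(\bar y,d_j) : j<N\}$ is not $m$-inconsistent.
\end{lem}

\pf
Let $\eta_1,\ldots,\eta_H$ list all functions $N\to N$. Choose boxes $B_1,\ldots,B_H\subseteq B$ such that each side of $B_h$ lies below the
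corresponding side of $B_{h+1}$, and choose $\bar t_h\in B_h(X)$.
For $i<N$ choose $\bar t_{i,h}\in B_h(X)$ such that $\theta(c_{\bar t_{i,h}},d_{\eta_h(i)})$ holds.
By indiscernibility some automorphism $\sigma_i$ maps $c_{\bar t_{i,h}}$ to $c_{\bar t_h}$ for all $h$.
In the family $(\theta(\bar y,\sigma_i(d_j)) : i,j<N)$ the path $\eta_h$ is realized by $c_{\bar t_h}$.
By Fact~\ref{NTP2 bound}, its rows are not $m$-inconsistent.
\epf

\noindent
In the next result several sequences are inserted, each one separately, into a common indiscernible sequence. Nothing is assumed about how they are related to each other.

\begin{prop}\label{transfer}
Let $X\subseteq Q$ be dense, let $\bar s$ be a tuple from $X$, and let $B_1,\ldots,B_r$ be boxes whose sides are pairwise disjoint and contain no
entry of $\bar s$. Let $U_l\subseteq Q\setminus X$ be contained in the union of the sides of $B_l$ and dense in each of them.
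Suppose that $c_{X\cup U_l}$ is indiscernible for each $l$. Let $\psi_l(w,\bar y_l)$ be formulas over $c_{\bar s}$, and suppose that some $w_0$ satisfies
\[ \psi_l(w_0,c_{\bar t}) \quad \text{for all } l\leq r \text{ and all } \bar t\in B_l(X). \]
Then there are $\bar u_l\in B_l(U_l)$ such that $\bigwedge_{l\leq r}\psi_l(w,c_{\bar u_l})$ is consistent.
\end{prop}

\pf
We use induction on $r$, for all tuples of variables $w$ at once. If $r=1$, then $c_{\bar u}\equiv_{c_{\bar s}}c_{\bar t}$ for all
$\bar u\in B_1(U_1)$ and $\bar t\in B_1(X)$, and we are done.

Let $r>1$ and suppose that the conclusion fails. Write $\psi$ for $\psi_r$ and $\chi(w,\bar y_1,\ldots,\bar y_{r-1})$ for $\bigwedge_{l<r}\psi_l(w,\bar y_l)$. Put
\[ \theta(\bar y;z,\rho) \ := \ \psi(z,\bar y)\ \wedge\ \neg\exists w\big(\chi(w,\rho)\wedge\psi(w,\bar y)\big). \]
For every $n$ we will find $z_1,\ldots,z_n,\rho_1,\ldots,\rho_n$ such that
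\begin{itemize}
\item[(a)] $\psi_l(z_i,c_{\bar t})$ holds for all $i\leq n$, $l<r$ and $\bar t\in B_l(X)$,
\item[(b)] $\chi(z_i,\rho_j)$ holds whenever $i<j\leq n$, and
\item[(c)] each $\theta(\bar y;z_i,\rho_i)$ is dense in $B_r$ along $c_X$.
\end{itemize}
This contradicts Lemma~\ref{dense formulas}, because the formulas in (c) are pairwise inconsistent. Indeed, if $i<j$ and $\bar y$ satisfies the $i$-th formula, then
by (b) the tuple $z_i$ witnesses that $\bar y$ does not satisfy the $j$-th.

Suppose that $F=(z_1,\ldots,z_n,\rho_1,\ldots,\rho_n)$ has been found. We claim that, after replacing $F$ by a conjugate over $c_X$, there is $\rho$ such that
\begin{align}\label{new rho}
&\chi(z_i,\rho) \text{ holds for all } i\leq n, \text{ and}\\
&\chi(w,\rho)\wedge\psi(w,c_{\bar u}) \text{ is inconsistent for all } \bar u\in B_r(U_r). \nonumber
\end{align}
By compactness it is enough to achieve~(\ref{new rho}) while preserving one formula $\xi\in\tp(F/c_X)$.
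Shrink $B_1,\ldots,B_{r-1}$, and with them $U_1,\ldots,U_{r-1}$, so that their sides avoid the indices of the parameters of $\xi$.
By (a), the induction hypothesis applies to the formulas $\xi\wedge\bigwedge_{i\leq n}\psi_l(z_i,\bar y_l)$, $l<r$, with $F$ in the role of $w_0$.
It gives a solution of $\xi$ and a tuple $\rho=(c_{\bar u_1},\ldots,c_{\bar u_{r-1}})$, with $\bar u_l\in B_l(U_l)$, for which the first line of~(\ref{new rho}) holds.
The second line holds for this $\rho$ since the conclusion of the proposition fails. This proves the claim.
Note that (a), (b) and (c) depend only on $\tp(F/c_X)$.

Choose an order isomorphism $f:X\cup U_r\to X$ which preserves each side of $B_r$ and is the identity outside these sides.
Let $\sigma$ be an automorphism with $\sigma(c_t)=c_{f(t)}$ for $t\in X\cup U_r$. It fixes $c_{\bar s}$.
Replace $F$ by $\sigma(F)$, and put $z_{n+1}=w_0$ and $\rho_{n+1}=\sigma(\rho)$.
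Condition (a) holds because $f$ is the identity on the sides of $B_1,\ldots,B_{r-1}$, and (b) follows from~(\ref{new rho}).
Condition (c) for $i\leq n$ survives because $f(X)$ is dense in $X$.
Finally, by~(\ref{new rho}) and the choice of $w_0$, the formula $\theta(\bar y;z_{n+1},\rho_{n+1})$ holds of $c_{\bar t}$ for all
$\bar t\in B_r(f(U_r))$, and $f(U_r)$ is dense in each side of $B_r$.
\epf

\begin{lem}\label{resilience}
Let $(e_n : n\in\mbZ\setminus\{0\})$ and $(b_j : j<\omega)$ be such that, for each $j$, putting $b_j$ in position $0$ gives an indiscernible sequence.
If $\{\psi(w,e_n) : n\neq 0\}$ is consistent, then $\{\psi(w,b_j) : j<\omega\}$ is not $m$-inconsistent for any $m$.
\end{lem}

\pf
Suppose that it is $m$-inconsistent. Let $\delta$ be the type of $(e_n)$ and let $N=N(\psi,m)$.
By compactness, for every cut of every $\delta$-sequence there is an infinite family of tuples, each of which can be inserted in the cut to give a $\delta$-sequence,
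whose instances of $\psi$ are $m$-inconsistent.
Fix a $\delta$-sequence indexed by $\mbQ\setminus\mbZ$. By recursion we get $b_\nu$, for nonempty $\nu\in\omega^{<\omega}$, such that
\begin{itemize}
\item the instances of $\psi$ at the immediate successors of any node are $m$-inconsistent, and
\item inserting $b_{\nu|1},b_{\nu|2},\ldots,b_\nu$ in the positions $1,2,\ldots,|\nu|$ gives a $\delta$-sequence.
\end{itemize}

Call a set $A$ of nodes {\em large} if there is $\nu$ such that every extension of $\nu$ has an extension with infinitely many immediate successors in $A$.
Suppose that $A\cup A'$ is large, with witness $\nu$, and that $A$ is not large. Then some $\nu'$ extending $\nu$ has no extension with infinitely many immediate
successors in $A$, and $\nu'$ witnesses that $A'$ is large. Hence there is an ultrafilter $\mcU$ on the nonempty nodes all of whose members are large.
A large set contains infinitely many immediate successors of one node, and it contains an infinite chain.

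Let $C$ be the set of all $(\nu_1,\ldots,\nu_N)$ such that $\bigwedge_l\psi(w,b_{\nu_l})$ is consistent.
Let $C'$ be $C$ or its complement, whichever belongs to the $N$-fold Fubini power of $\mcU$.
We can then choose finite sets $S_1,\ldots,S_N$ with $S_1\times\ldots\times S_N\subseteq C'$, one after the other, where $S_l$ may be any finite subset of
a member of $\mcU$ which depends on $S_1,\ldots,S_{l-1}$.

If $C'=C$, let each $S_l$ consist of $N$ immediate successors of one node. This contradicts Fact~\ref{NTP2 bound}.
Otherwise let each $S_l$ be a chain, as long as we please, whose nodes are longer than those of $S_{l-1}$.
By compactness we obtain a dense set $X\subseteq\mbQ$, open intervals $I_1<\ldots<I_N$, sets $U_l\subseteq I_l\setminus X$ dense in $I_l$, and a sequence $c$, such that each
$c_{X\cup U_l}$ is a $\delta$-sequence and $\bigwedge_l\psi(w,c_{u_l})$ is inconsistent whenever $u_l\in U_l$ for all $l$.
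But $\{\psi(w,c_t) : t\in X\}$ is consistent, so this contradicts Proposition~\ref{transfer}.
\epf

\noindent
Proposition~\ref{transfer} passes from one indiscernible sequence to several. The next lemma goes in the opposite direction.

\begin{lem}\label{merging}
Let $Q=X\cup U\cup V$ be a coloured order, where $X$ and $V$ are two colours and $U$ is the union of the remaining ones.
Suppose that $c$ is colour-indiscernible over $b$ and that $c_{X\cup U}$ and $c_{X\cup V}$ are $\delta$-sequences.
Then there is a $\delta$-sequence $e$, indexed by $Q$, such that
\[ e_{X\cup U}\equiv_b c_{X\cup U} \quad\text{and}\quad e_{X\cup V}\equiv_b c_{X\cup V}. \]
\end{lem}

\pf
Suppose not. By compactness there are nonempty increasing tuples $\bar s$ from $X$, $\bar u$ from $U$ and $\bar v$ from $V$, and formulas $\psi$ and $\chi$, such that
$\psi(b,c_{\bar s},c_{\bar u})$ and $\chi(b,c_{\bar s},c_{\bar v})$ hold, while
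\begin{equation}\label{obstruction}
\psi(w,e_{\bar s},e_{\bar u})\wedge\chi(w,e_{\bar s},e_{\bar v}) \ \text{ is inconsistent for every $\delta$-sequence } e.
\end{equation}
Let $N$ be large, and let $R$ be a coloured order with the colours $Y$, $E_j$ and $D_{j,\gamma}$, where $1\leq j\leq N$ and $\gamma$ ranges over the colours contained in $U$.
Put $E=\bigcup_jE_j$ and $D_j=\bigcup_\gamma D_{j,\gamma}$. We write $E_{<j}$ for $\bigcup_{i<j}E_i$, and use similar notation for other unions.

\medskip\noindent
{\bf Claim.} For each $n\leq N$ there are a sequence $g$ on $Y\cup E\cup D_{\leq n}$ and tuples $b_1,\ldots,b_n$ such that
\begin{itemize}
\item[(a)] the restrictions of $g$ to $Y\cup E$, to $Y\cup D_{\leq n}$, and to $Y\cup D_j\cup E_j$ for $j\leq n$, are $\delta$-sequences, and
\item[(b)] if $j\leq n$ and $\bar t$ is an increasing tuple from $Y\cup D_j\cup E_{<j}$, then $(b_j,g_{\bar t})\equiv(b,c_{\bar t'})$ for the increasing tuples
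$\bar t'$ which have the corresponding colours, where $Y$ corresponds to $X$, $D_{j,\gamma}$ to $\gamma$, and $E_{<j}$ to $V$.
\end{itemize}

\smallskip\noindent
{\em Proof of the claim.}
For $n=0$ take any $\delta$-sequence. Suppose that $g$ and $b_1,\ldots,b_{n-1}$ are given. By Fact~\ref{extraction}(i) we may assume that $g$ is colour-indiscernible.
Embed $Y\cup E\cup D_{\leq n}$ into $Q$ in such a way that $E_{<n}$ goes into $V$, each $D_{n,\gamma}$ goes into $\gamma$, and all other colours go into $X$.
Let $c'$ be the pullback of $c$. It is colour-indiscernible over $b$, and its restrictions to $Y\cup E\cup D_{<n}$ and to $Y\cup E_{\geq n}\cup D_{\leq n}$ are $\delta$-sequences.
So (a) and (b) will hold for $n$ if we find $b_n$ and $g_{D_n}$ such that
\begin{align*}
(b_n,\,g_{D_n},\,g_{Y\cup E}) \ &\equiv\ (b,\,c'_{D_n},\,c'_{Y\cup E}) \quad\text{and}\\
(b_n,\,g_{D_n},\,g_{Y\cup D_{<n}}) \ &\equiv\ (b,\,c'_{D_n},\,c'_{Y\cup D_{<n}}).
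\end{align*}
For $n=1$ only the first condition matters, and it can be met since $g_{Y\cup E}\equiv c'_{Y\cup E}$. Let $n>1$.
A finite part of the two conditions has the form
\begin{equation}\label{finite part}
\psi_1(w,g_{\bar q},g_{\bar u_1})\wedge\psi_2(w,g_{\bar q},g_{\bar u_2}),
\end{equation}
where $w$ stands for $(b_n,g_{\bar p})$, and $\bar p,\bar q,\bar u_1,\bar u_2$ are nonempty increasing tuples from $D_n$, $Y$, $E$ and $D_{<n}$, respectively.
Choose boxes $B_l\ni\bar u_l$ with pairwise disjoint sides which avoid $\bar p$ and $\bar q$.
Let $U_l$ consist of those points of each side of $B_l$ which have the same colour as the entry of $\bar u_l$ in that side.
Then $(b,c'_{\bar p})$ satisfies $\psi_l(w,c'_{\bar q},c'_{\bar t})$ for all $\bar t\in B_l(U_l)$.
The restriction of $c'$ to $\bar q\cup U_1\cup U_2$ is a $\delta$-sequence. Hence an automorphism carries it, side by side, onto the restriction of $g$ to $\bar q$ together with the
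points of $Y$ in the sides of $B_1$ and $B_2$. The image of $(b,c'_{\bar p})$ can therefore serve as $w_0$ in Proposition~\ref{transfer}, applied to $g$ with $Y$ in the place of $X$.
We conclude that~(\ref{finite part}) is consistent when $\bar u_1$ and $\bar u_2$ are replaced by some tuples from $B_1(U_1)$ and $B_2(U_2)$.
As $g$ is colour-indiscernible, (\ref{finite part}) itself is consistent. The claim follows by compactness.
\hfill$\square$

\medskip
Take $g$ and $b_1,\ldots,b_N$ from the claim. In $R$ choose a tuple $\bar q$ from $Y$ and boxes $B$ and $B'$ such that the entries of $\bar q$, the sides of $B$ and the sides of $B'$
are ordered like the entries of $\bar s$, $\bar u$ and $\bar v$. Let $\rho_j=g_{\bar t}$ for some $\bar t\in B'(E_j)$, and put
\[ \theta_j(\bar y) \ := \ \psi(b_j,g_{\bar q},\bar y)\ \wedge\ \neg\exists w\big(\psi(w,g_{\bar q},\bar y)\wedge\chi(w,g_{\bar q},\rho_j)\big). \]
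Let $\bar t\in B(D_j)$ have colours corresponding to those of $\bar u$. Then $g_{\bar t}$ satisfies the first conjunct by (b), and the second by (a) and~(\ref{obstruction}).
So $\theta_j$ is dense in $B$ along the $\delta$-sequence $g_{Y\cup D_{\leq N}}$.
If $i<j$, then $\chi(b_j,g_{\bar q},\rho_i)$ holds by (b), so $\theta_i\wedge\theta_j$ is inconsistent.
The $\theta_j$ are instances of one formula which does not depend on $N$. For large $N$ this contradicts Lemma~\ref{dense formulas}.
\epf

\begin{cor}\label{merging many}
Let $c$ be indexed by a coloured order with the colours $X,V_1,\ldots,V_N$, and suppose that $c_{X\cup V_j}$ is a $\delta$-sequence for each $j$.\\
(i) For every $b$ there is a $\delta$-sequence $e$ on the same order such that, for each $j$, a formula over $b$ which holds of all increasing tuples from $c_{V_j}$
also holds of all increasing tuples from $e_{V_j}$.\\
(ii) If $N=N(\varphi,m)$ and $\varphi(c_t,b_j)$ holds for all $j$ and all $t\in V_j$, then $\{\varphi(x,b_j) : 1\leq j\leq N\}$ is not $m$-inconsistent.
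\end{cor}

\pf
(i) By Fact~\ref{extraction}(i) we may assume that $c$ is colour-indiscernible over $b$.
We show by induction on $n$ that there is a $\delta$-sequence $e$ on $X\cup V_{\leq n}$ with $e_{X\cup V_j}\equiv_b c_{X\cup V_j}$ for all $j\leq n$.
The case $n=1$ is trivial. Given $e$ for $n$, apply an automorphism over $b$ to get $e_X=c_X$, and extend $e$ by $c_{V_{n+1}}$.
Make the result colour-indiscernible over $b$; this does not change the types over $b$ of the restrictions to the sets $X\cup V_j$.
Now apply Lemma~\ref{merging} with $U=V_{\leq n}$ and $V=V_{n+1}$.

(ii) Apply (i) with $b=(b_1,\ldots,b_N)$. Each $\varphi(x,b_j)$ is dense along $e$, so Lemma~\ref{dense formulas} applies.
\epf

\section{Finiteness of burden}\label{Finiteness of burden}

\noindent
By Lemma~\ref{few arrays}, Theorem~\ref{finite burden} is a special case of the following.

\begin{theor}\label{finite burden general}
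If $T$ is NTP$_2$ and has few arrays, then every finite tuple of variables has finite burden.
\end{theor}

\noindent
The main step, Proposition~\ref{witnessing}, does not need the assumption about arrays.
Let $(a_{j,t} : j,t\in\mbQ)$ be an indiscernible array. We call $j$ the {\em row} and $t$ the {\em column} of $a_{j,t}$, and write $a_{j,\tau}$ for $(a_{j,t} : t\in\tau)$.
For $K,\tau\subseteq\mbQ$ and $j\in K$ let
\[ P(j,K,\tau) \ = \ \{a_{j',t} : t\notin\tau, \text{ and } j'=j \text{ or } j'\notin K\}. \]
Throughout this section $I=[0,1]\cap\mbQ$.

\begin{defin}\label{separated}{\rm
The array is {\em separated} if $\bigcup_{j\in I}\tp\big(a_{j,0}/P(j,I,I)\big)$ is inconsistent.
}\end{defin}

\noindent
Whether an array is separated depends only on its type.

\begin{lem}\label{many columns}
Let $T$ be NTP$_2$ and suppose that the array is not separated. Then for every finite $\tau\subseteq\mbQ$ the set
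$\bigcup_{j\in I}\tp\big(a_{j,\tau}/P(j,I,\tau)\big)$ is consistent.
\end{lem}

\pf
The assumption and indiscernibility give
\begin{equation}\label{one column}
\bigcup_{j\in K}\tp\big(a_{j,t^*}/P(j,K,\{t^*\})\big) \ \text{ is consistent}
\end{equation}
for every $t^*\in\mbQ$ and every closed bounded interval $K$ with rational endpoints,
because each finite part of this set is conjugate to a part of the set in Definition~\ref{separated}.

We use induction on $|\tau|$, the case $\tau=\emptyset$ being trivial. Let $\bar x$ realize the set for $\tau$, and let $t^*\notin\tau$.
The rows in $I$ form an indiscernible sequence over the rows outside $I$. By Ramsey's theorem and an automorphism, we may assume that this sequence remains indiscernible
when $\bar x$ is added to the base.

Consider a formula $\psi(z;a_{j,\tau},a_{j,\sigma},r)$ which is satisfied by $a_{j,t^*}$ for one, and hence every, $j\in I$.
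Here $\sigma$ is a finite set of columns outside $\tau\cup\{t^*\}$, and $r$ is a tuple of entries whose rows are outside $I$ and whose columns are outside $\tau\cup\{t^*\}$.
By compactness it suffices to show, for each such formula, that
\begin{equation}\label{new row}
\{\psi(z;\bar x,a_{j,\sigma},r) : j\in I\} \ \text{ is consistent.}
\end{equation}

Choose a closed interval $K$ which has $I$ in its interior and contains no row of $r$.
Choose an increasing sequence $(j_n : n\in\mbZ\setminus\{0\})$ in $K$ with $j_n<0$ for $n<0$ and $j_n>1$ for $n>0$.
Choose also an increasing sequence of rationals $(\varepsilon_n : n\in\mbZ\setminus\{0\})$ such that $\varepsilon_n$ has the sign of $n$, and $|\varepsilon_n|$ is less than half the distance between any
two distinct columns among $\tau$, $\sigma$, $t^*$ and the columns of $r$. Put
\[ e_n=(a_{j_n,\tau+\varepsilon_n},\,a_{j_n,\sigma},\,r). \]
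For $j\in I$, putting $(a_{j,\tau},a_{j,\sigma},r)$ in position $0$ of $(e_n)$ gives an indiscernible sequence.
The entries of $a_{j,\sigma}$, of $r$ and of all $e_n$ belong to $P(j,I,\tau)$, and $\bar x\equiv_{P(j,I,\tau)}a_{j,\tau}$.
So putting $(\bar x,a_{j,\sigma},r)$ in position $0$ also gives an indiscernible sequence.
Moreover $\psi(a_{j_n,t^*};e_n)$ holds by indiscernibility of the array, and the entries of $e_n$ belong to $P(j_n,K,\{t^*\})$.
Thus $\{\psi(z;e_n) : n\neq 0\}$ is consistent by~(\ref{one column}).
By Lemma~\ref{resilience}, the family in~(\ref{new row}) is not $m$-inconsistent for any $m$. Its parameters form an indiscernible sequence, so it is consistent.
\epf

\begin{prop}\label{witnessing}
Let $T$ be NTP$_2$ and let $(a_{j,t})$ be an indiscernible array. Suppose that $\{\varphi(x,b_j) : j\in\mbQ\}$ is $m$-inconsistent and that
$\varphi(a_{j,t},b_j)$ holds for all $j$ and $t$. Then the array is separated.
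\end{prop}

\pf
Suppose not. Let $N=N(\varphi,m)$, pick distinct $j_1,\ldots,j_N\in I$, and partition $\mbQ$ into dense sets $X,V_1,\ldots,V_N$.
By Lemma~\ref{many columns} and compactness there is $c_X$ which, for every $j\in I$, has the same type as $a_{j,X}$ over $\{a_{j,t} : t\notin X\}$.
For $t\in V_p$ put $c_t=a_{j_p,t}$. Then each $c_{X\cup V_p}$ is a $\delta$-sequence, where $\delta$ is the type of a row of the array,
and $\varphi(c_t,b_{j_p})$ holds for $t\in V_p$. This contradicts Corollary~\ref{merging many}(ii).
\epf

\noindent
{\bf Proof of Theorem~\ref{finite burden general}.}
Fix the variables $x$, and let $\Delta$ be the finite set of types of separated arrays of tuples of length $|x|$.
For each $\alpha\in\Delta$, compactness and indiscernibility give a formula $\theta_\alpha$, a number $m_\alpha$ and a finite set of positions such that the following holds
in every array of type $\alpha$. If $d_j$ lists the entries in row $j$ and in certain fixed columns outside $I$, followed by certain fixed entries with row and column outside $I$, then
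\[ \theta_\alpha(x,d_j)\in\tp\big(a_{j,0}/P(j,I,I)\big) \ \text{ for } j\in I, \]
and $\{\theta_\alpha(x,d_j) : j\in I\}$ is $m_\alpha$-inconsistent. We show that the burden of $x$ is at most
\[ N^*=\sum_{\alpha\in\Delta}N(\theta_\alpha,m_\alpha). \]

Take an inp-pattern of depth $n>N^*$, given by $\varphi_i$, $m_i$ and $b_{i,j}$.
For each path choose a realization, and apply Fact~\ref{extraction}(ii) to the tuples which consist of this realization and the parameters of the path.
We obtain an indiscernible array $(c_\eta : \eta\in\mbQ^n)$ and new parameters $b_{i,j}$, $j\in\mbQ$, such that the rows are still $m_i$-inconsistent and
$\varphi_i(c_\eta,b_{i,\eta(i)})$ holds for all $i$ and $\eta$.

For $i<n$ define $a^i_{j,t}=c_\eta$, where $\eta(i)=j$ and $\eta(i')=t$ for all $i'\neq i$.
This is an indiscernible array, and $\varphi_i(a^i_{j,t},b_{i,j})$ holds. By Proposition~\ref{witnessing} its type $\alpha_i$ belongs to $\Delta$.
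Let $d^i_j$ be the parameters described above, taken from this array.

Let $\eta\in I^n$ and $i<n$. The tuples $c_\eta$ and $a^i_{\eta(i),0}$ have indices which agree in coordinate $i$ and lie in $I$ in all other coordinates.
The entries of $d^i_{\eta(i)}$ have indices which lie outside $I$ in all coordinates other than $i$.
Hence $c_\eta$ and $a^i_{\eta(i),0}$ have the same type over $d^i_{\eta(i)}$, so $c_\eta$ satisfies $\theta_{\alpha_i}(x,d^i_{\eta(i)})$.
Thus the formulas $\theta_{\alpha_i}(x,d^i_j)$, for $i<n$ and $j\in I$, have $m_{\alpha_i}$-inconsistent rows and consistent paths.
As $n>N^*$, some $\alpha$ is equal to $\alpha_i$ for at least $N(\theta_\alpha,m_\alpha)$ values of $i$. This contradicts Fact~\ref{NTP2 bound}.
\epf

\section{Simplicity and the strict order property}\label{Strict order}

\noindent
By Lemma~\ref{few arrays}, Theorem~\ref{dichotomy} is a special case of the following.

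\begin{theor}\label{dichotomy general}
If $T$ is NTP$_2$, has few arrays and does not have the strict order property, then $T$ is simple.
\end{theor}

\noindent
We begin with one more lemma about arbitrary NTP$_2$ theories. Fix $\delta$ and formulas $\psi(w,y_1,\ldots,y_\ell)$ and $\chi(w,y_1,\ldots,y_\ell)$.
A {\em shuffle} is a word $\pi$ with $\ell$ letters $u$ and $\ell$ letters $v$.
We say that $w$ {\em realizes $\pi$ on} a sequence of length $2\ell$ if $\psi(w,\cdot)$ holds of the terms in the $u$-positions and $\chi(w,\cdot)$ holds of the terms in the $v$-positions.
Call $\pi$ {\em repeatable} if, for every $n$, some $w$ realizes $\pi$ on each of the $n$ successive blocks of length $2\ell$ in a $\delta$-sequence of length $2\ell n$.

\begin{lem}\label{shuffles}
If $T$ is NTP$_2$ and one shuffle is repeatable, then every shuffle is repeatable.
\end{lem}

\pf
It is enough to show that if $\pi$ is repeatable and $\pi'$ is obtained by changing one factor $uv$ of $\pi$ to $vu$, then $\pi'$ is repeatable; the opposite change is symmetric.
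Fix $n$, and let $\Theta(w,\bar y)$ say that $w$ realizes $\pi$ on each of $n$ successive blocks.
In a $\delta$-sequence indexed by $\mbQ$ choose open intervals $I_0<I_1<\ldots$\,.
In $I_i$ choose increasing tuples $\bar t_{i,j}$ of length $2\ell n$, for $j<\omega$, as follows.
The entries outside the $n$ copies of the distinguished factor do not depend on $j$.
For each copy of that factor, the pair of entries chosen for $j$ lies below the pair chosen for $j+1$.

The instances of $\Theta$ at the $\bar t_{i,j}$ have consistent paths, since $\pi$ is repeatable.
All pairs of instances from a common row have conjugate parameters, and by NTP$_2$ the rows are not 2-inconsistent.
So some $w$ satisfies the instances at both $\bar t_{0,0}$ and $\bar t_{0,1}$.
In each copy of the distinguished factor, take the $v$-entry from $\bar t_{0,0}$ and the $u$-entry from $\bar t_{0,1}$, and keep the other entries.
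Then $w$ realizes $\pi'$ on each of the resulting $n$ blocks.
\epf

\noindent
From now on $T$ satisfies the assumptions of Theorem~\ref{dichotomy general}.
Fix $\delta$ and a finite tuple $\rho$. Let $\mcE$ be the set of types over $\rho$ of infinite $\rho$-indiscernible $\delta$-sequences. It is finite.
For $\tau\in\mcE$ let $\tau|\ell$ be the corresponding type of increasing $\ell$-tuples.
Write $\tau\approx\tau'$ if there is a $\delta$-sequence on a coloured order with two colours whose restrictions to these colours have the types $\tau$ and $\tau'$.

The relation $\approx$ is clearly reflexive and symmetric. It is also transitive. For if $\tau_1\approx\tau$ and $\tau\approx\tau_2$, then we can move the two witnesses over $\rho$ so that they
share the part of type $\tau$, and apply Corollary~\ref{merging many}(i) with this part as $c_X$.

\begin{lem}\label{concatenation}
Suppose that $J$ and $J'$ are infinite $\rho$-indiscernible sequences, of types $\tau_0$ and $\tau_1$, and that $J$ followed by $J'$ is a $\delta$-sequence. Then $\tau_0\approx\tau_1$.
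\end{lem}

\pf
Suppose that $\tau_0\not\approx\tau_1$. By compactness and the finiteness of $\mcE$ there is $\ell$ such that
\begin{align}\label{no alternation}
&\text{if } \tau\not\approx\tau', \text{ then there is no $\delta$-sequence } y_1,y'_1,\ldots,y_\ell,y'_\ell\\
&\text{with } (y_1,\ldots,y_\ell)\models\tau|\ell \text{ and } (y'_1,\ldots,y'_\ell)\models\tau'|\ell. \nonumber
\end{align}
In particular $\tau\not\approx\tau'$ implies $\tau|\ell\neq\tau'|\ell$.
Since $T$ is $\omega$-categorical, $\tp(\rho)$ is isolated by a formula $q(w)$, and for each $\tau\in\mcE$ there is a formula $\psi_\tau(w,y_1,\ldots,y_\ell)$ which implies $q(w)$ and
is such that $\psi_\tau(\rho,\cdot)$ isolates $\tau|\ell$.
By Ramsey's theorem and compactness there is $L$ such that every $\delta$-sequence of length $L$ has a subsequence which realizes $\tau|\ell$ for some $\tau\in\mcE$.
For $\bar y$ of length $L$, let $P(w,\bar y)$ say that some subsequence of $\bar y$ satisfies $\psi_\tau(w,\cdot)$ for some $\tau\approx\tau_0$.
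Then $P(\rho,\cdot)$ holds of the increasing $L$-tuples of $J$ and fails for those of $J'$.

Let $(\bar y_s : s\in\mbQ)$ be successive blocks of length $L$ which together form a $\delta$-sequence.
For a word $\eta\in\{0,1\}^{2n}$ let $\Gamma_\eta(w)$ be the conjunction of $q(w)$, of $P(w,\bar y_i)$ for the integers $i<2n$ with $\eta(i)=1$, and of $\neg P(w,\bar y_i)$ for the
other integers $0\leq i<2n$. We have just seen that $\Gamma_\eta$ is consistent for $\eta=1^n0^n$.

We now use the argument of \cite[Theorem II.4.7]{She} to show that consistency is preserved when a factor $10$ of $\eta$ is changed to $01$.
Suppose that it is lost by such a change at the places $i,i+1$, and let $\xi(w)$ be the conjunction of the conjuncts which are not affected.
By indiscernibility, whenever $i\leq s<s'\leq i+1$, the set defined by $\xi(w)\wedge P(w,\bar y_{s'})$ is properly contained in the set defined by $\xi(w)\wedge P(w,\bar y_s)$.
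This gives the strict order property, contrary to assumption.

Hence $\Gamma_\eta$ is consistent for $\eta=(10)^n$, for every $n$. After an automorphism its solution is $\rho$.
A block which satisfies $P(\rho,\cdot)$ has a subsequence realizing $\tau|\ell$ for some $\tau\approx\tau_0$.
By the choice of $L$, a block which does not satisfy it has a subsequence realizing $\tau'|\ell$ for some $\tau'\not\approx\tau_0$.
Since $\mcE$ is finite, one pair $(\tau,\tau')$ occurs in arbitrarily many of the $n$ pairs of blocks as $n$ grows. For this pair, the shuffle $u^\ell v^\ell$ is repeatable with respect to
$\psi_\tau$ and $\psi_{\tau'}$. By Lemma~\ref{shuffles}, so is $(uv)^\ell$. But $\tau\not\approx\tau'$ by transitivity, so this contradicts~(\ref{no alternation}).
\epf

\noindent
{\bf Proof of Theorem~\ref{dichotomy general}.}
Suppose that $\varphi(x,y)$, $m$ and $(b_\nu : \nu\in\omega^{<\omega})$ witness that $T$ is not simple, and let $N=N(\varphi,m)$.
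We choose a branch $b_0,b_1,\ldots$ and tuples $a_0,a_1,\ldots$ by recursion.
By $\omega$-categoricity, infinitely many immediate successors of the last chosen node (of the root, if $i=0$) have the same type over $a_0,\ldots,a_{i-1}$. Let $b_i$ be one of them, and let
$a_i$ satisfy $\varphi(x,b_h)$ for all $h\leq i$.
Then $b_i$ has $N$ conjugates over $a_0,\ldots,a_{i-1}$ whose instances of $\varphi$ are $m$-inconsistent.
Over any fixed number of the $a_h$, this property is expressed by a formula, again by $\omega$-categoricity.
So by extracting an indiscernible sequence, and using compactness, we get an indiscernible sequence $(a_t,b_t : t\in\mbQ)$ and tuples $b^1,\ldots,b^N$ such that
\begin{itemize}
\item $\varphi(a_t,b_0)$ holds for all $t>0$,
\item each $b^j$ is conjugate to $b_0$ over $J=(a_t : t<0)$, and
\item $\{\varphi(x,b^j) : 1\leq j\leq N\}$ is $m$-inconsistent.
\end{itemize}
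Let $\delta$ be the type of $(a_t)$ and let $\rho=(b^1,\ldots,b^N)$.
Let $J_j$ be the image of $(a_t : t>0)$ under an automorphism which fixes $J$ and maps $b_0$ to $b^j$.
Then $J$ followed by $J_j$ is a $\delta$-sequence, and all terms of $J_j$ satisfy $\varphi(x,b^j)$.
Replace $J,J_1,\ldots,J_N$, one at a time, by a sequence extracted from it which is indiscernible over $\rho$ and the other sequences.
This preserves the two properties just stated, and in the end all the sequences are $\rho$-indiscernible. Let $\tau,\tau_1,\ldots,\tau_N$ be their types over $\rho$.

By Lemma~\ref{concatenation}, $\tau\approx\tau_j$ for every $j$. Move the $N$ witnesses over $\rho$ so that they share the part of type $\tau$.
This gives a sequence $c$ on a coloured order with colours $X,V_1,\ldots,V_N$, such that each $c_{X\cup V_j}$ is a $\delta$-sequence and $c_{V_j}$ has type $\tau_j$ over $\rho$.
In particular $\varphi(c_t,b^j)$ holds for $t\in V_j$. This contradicts Corollary~\ref{merging many}(ii).
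\epf

Homogeneity was used only through Lemma~\ref{few arrays}. In Section~\ref{Finiteness of burden} that lemma made the set $\Delta$ finite.
In the present section it made $\mcE$ finite and gave $\omega$-categoricity, which together allowed us to describe an $\approx$-class by the single formula $P$.

\end{document}
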